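# The Kernel Unipotent Conjecture fails for n ≥ 5 and holds for n = 4 at odd primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the maximal pro-$p$ Galois group of a field containing a root of unity of order $p$. Mináč and Tân conjectured that the $n$-th Zassenhaus subgroup of $G$ is the intersection of the kernels of all representations $G\to U_n(\mathbb F_p)$. We disprove this for every prime $p$ and every $n\ge5$, already for the field $\mathbb C(x,y)$. We prove it for all fields when $n=4$ and $p$ is odd. Thus for odd $p$ the conjecture holds exactly when $n\le 4$.

## 1. Introduction

Fix a prime $p$. The Zassenhaus filtration of a pro-$p$ group $G$ is
$$G_{(n)}=\prod_{ip^j\ge n}\gamma_i(G)^{p^j},$$
where $\gamma_i(G)$ is the lower central series. Let $U_n$ be the group of upper unitriangular $n\times n$ matrices over $\mathbb F_p$. Let $N_n(G)$ be the intersection of the kernels of all continuous homomorphisms $G\to U_n$. One always has $G_{(n)}\subseteq N_n(G)$.

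Throughout, $F$ is a field containing a root of unity of order $p$, and $G_F(p)$ is the maximal pro-$p$ quotient of its absolute Galois group $G_F$.

**Kernel $n$-Unipotent Conjecture** (Mináč–Tân [MT1, Conjecture 8.3], [MT2]). *For $G=G_F(p)$ and $n\ge3$, one has $N_n(G)=G_{(n)}$.*

### Previous results

The equality $N_n(G)=G_{(n)}$ was known in the following cases.

* For $n=3$ and all fields, by Villegas and Mináč–Spira [MSp] for $p=2$, and by Efrat–Mináč [EMi] for odd $p$.
* For all $n$ when $G$ is free, by Efrat [E1].
* For all $n$ for odd rigid fields and for Demushkin groups of rank 2, by Mináč–Tân [MT2].
* For $n=4$ and Demushkin groups, by Mináč–Tân (see the introduction of [MTT]).

Mináč, Tân and Trà [MTT] recently proved a variant with larger target groups. The appendix to [MT2] gives pro-$p$ groups for which the equality fails, but does not realize them as groups $G_F(p)$. To my knowledge, the conjecture was open for every pair $(n,p)$ with $n\geq4$.

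### New results

**Theorem A.** *Let $p$ be any prime and $n\ge5$. Then $N_n(G)\ne G_{(n)}$ for $G=G_F(p)$ in each of the following cases:*

1. *$F$ is finitely generated of transcendence degree at least 2 over an algebraically closed field $k_0$ of characteristic 0;*
2. *$F=k_0(x,y)$, where $k_0$ is any field of characteristic 0 containing $\mu_p$.*

The bound in (1) is sharp, since in transcendence degree at most 1 the group is free by Tsen's theorem.

**Theorem B.** *If $p$ is odd, then $N_4(G)=G_{(4)}$ for $G=G_F(p)$ and every $F$.*

Theorems A and B decide the conjecture for every pair $(n,p)$ with $n\ge4$, except $(4,2)$, which I leave open. There are also finitely generated counterexamples, and counterexamples in positive characteristic.

**Theorem C.** *Let $n\ge p^2+p+3$. Then $N_n(G)\neq G_{(n)}$ for the free pro-$p$ product $G=\mathbb Z_p^3*\mathbb Z_p$. The same holds for $G=G_F(p)$, where $F=k_0(t_1,t_2,t_3)$ and $k_0$ is algebraically closed of characteristic different from $p$.*

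The group $\mathbb Z_p^3*\mathbb Z_p$ is of elementary type and is an absolute Galois group [E2, Example 3.3].

### Method

Theorem C draws its setting, groups of elementary type, from Efrat's paper on symbol length, and its proof resembles an argument in that paper [E2, Propositions 4.2 and 6.3]. There, a homomorphism to a fixed finite $p$-group sees only boundedly many directions of an abelian inertia subgroup. If that subgroup is large, then after a change of basis the homomorphism kills a generator.

For the superdiagonal of $U_n$, we prove a similar bound, independent of $n$: each run of nonzero superdiagonal entries sees only *one* direction. This gives Theorem C. For Theorem A, we replace commuting inertia elements by two derivations of a residue field of characteristic $p$. The Lie polynomial used there is modelled on the known obstruction to expressing weight-four multiple polylogarithms through $\mathrm{Li}_4$ (compare [G1]).

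Theorem B uses different tools. It rests on a mod $p$ exactness statement for Goncharov's weight-three complex, Proposition 5.1. The cocycle in its proof, and its extension to $GL_4$, are adapted from Goncharov [G1, G2]. We verify the identities directly to avoid denominators. For related results with rational coefficients, see [B, KRS].

## 2. Leading terms

Put $V=H^1(G,\mathbb F_p)$. For $G=G_F(p)$, Kummer theory identifies $V$ with $F^\times/F^{\times p}$. We write $V$ additively and denote the class of $a$ by $[a]$. By Merkurjev–Suslin [MS], the kernel of the cup product $V\otimes V\to H^2(G_F,\mathbb F_p)$ is spanned by the tensors $[a]\otimes[1-a]$.

An *$m$-filtered module* is a finite continuous $\mathbb F_p[G]$-module $M$ with submodules
$$M=M^0\supseteq M^1\supseteq\dots\supseteq M^{m+1}=0$$
such that $G$ acts trivially on $\operatorname{gr}M$. For $g\in G_{(j)}$, the operator $g-1$ induces an endomorphism $\sigma_j(g)$ of degree $j$ of $\operatorname{gr}M$. The map $\sigma_j$ is additive and kills $G_{(j+1)}$. It satisfies
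$$\sigma_{i+j}([g,h])=[\sigma_i(g),\sigma_j(h)],\qquad \sigma_p(g^p)=\sigma_1(g)^p.$$
The group $G_{(m+1)}$ acts trivially on $M$. An element $g\in G_{(m)}$ acts trivially if and only if $\sigma_m(g)=0$. We write $\sigma_1=\sum_i\chi_iE_i$, with $\chi_i\in V$ and $E_i\in\operatorname{End}(\operatorname{gr}M)$.

A homomorphism $\rho:G\to U_{m+1}$ gives such a module. Here $\chi_i=\rho_{i,i+1}$, and $E_i$ is the matrix unit $E_{i,i+1}$. The entry $\rho_{i,i+2}$ shows that $\chi_i\cup\chi_{i+1}=0$.

Let $\ell$ be a multilinear Lie monomial of degree $m$, also viewed as a group commutator. For a continuous character $\theta$ of $G_{(m)}/G_{(m+1)}$, the function
$$t_\theta(g_1,\dots,g_m)=\theta(\ell(g_1,\dots,g_m))$$
is continuous and multilinear. Hence $t_\theta\in V^{\otimes m}$. By Pontryagin duality, each linear form $\Phi:V^{\otimes m}\to\mathbb F_p$ determines an element $\ell_G(\Phi)\in G_{(m)}/G_{(m+1)}$ such that
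$$\theta(\ell_G(\Phi))=\Phi(t_\theta)\quad\text{for all }\theta. \tag{2.1}$$
The image of $\ell_G$ is a closed subgroup containing all commutators $\ell(g_1,\dots,g_m)$. Applying (2.1) to the matrix coefficients of $\sigma_m$ gives
$$\sigma_m(\ell_G(\Phi))=\sum_{i_1,\dots,i_m}\Phi(\chi_{i_1},\dots,\chi_{i_m})\,\ell(E_{i_1},\dots,E_{i_m}). \tag{2.2}$$

Let $k$ be a field of characteristic $p$. For an additive map $X:V\to k$ and a filtered module $M$, put
$$\mathbf X=\sum_iX(\chi_i)\otimes E_i\in k\otimes\operatorname{End}(\operatorname{gr}M).$$

**Lemma 2.1.** *Let $X_1,\dots,X_r:V\to k$ and $\varepsilon:k\to\mathbb F_p$ be additive. Let $L$ be a homogeneous Lie polynomial of degree $m$ over $\mathbb F_p$. There is $g\in G_{(m)}$ such that, for every $m$-filtered module,*
$$\sigma_m(g)=(\varepsilon\otimes1)\,L(\mathbf X_1,\dots,\mathbf X_r).$$

*Proof.* By additivity, assume $L=\ell(X_{j_1},\dots,X_{j_m})$. Apply (2.2) to $\Phi(v_1,\dots,v_m)=\varepsilon\big(X_{j_1}(v_1)\cdots X_{j_m}(v_m)\big)$. ∎

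## 3. Proof of Theorem C

Put $m=n-1$, so that $m-1\ge p^2+p+1$. Suppose $x_1,x_2,x_3\in G$ commute, and let $z\in G$. Choose $a_1,\dots,a_{m-1}$ of the form $x_1^{e_1}x_2^{e_2}x_3^{e_3}$, with exponent vectors that are nonzero modulo $p$ and represent all points of $\mathbb P^2(\mathbb F_p)$. Put
$$w=[a_1,[a_2,\dots,[a_{m-1},z]\dots]]\in G_{(m)}.$$

**The element $w$ lies in $N_n(G)$.** Let $\rho:G\to U_n$ have superdiagonal $\chi_1,\dots,\chi_m$. Put
$$\omega_i=(\chi_i(x_1),\chi_i(x_2),\chi_i(x_3))\in\mathbb F_p^3.$$
Since the matrices $\rho(x_s)$ commute, $\omega_i\wedge\omega_{i+1}=0$.

The corner entry of $\rho(w)$ is a signed sum of products
$$\chi_j(z)\prod_{i\ne j}\chi_i(a_{\pi(i)}),$$
in each of which every $a_s$ occurs once. If $\omega_i=0$ for some $i\ne j$, the product vanishes. Otherwise the $\omega_i$ with $i<j$ are all proportional, and so are those with $i>j$. Together they span at most a plane. Some $a_s$ is therefore killed by every $\chi_i$ with $i\neq j$, and the product again vanishes. Thus $\rho(w)=1$.

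**Choosing $x_s,z$ so that $w\notin G_{(n)}$.** Let $q\ge m$ be a power of $p$. Put $\Gamma=(\mathbb Z/q)^3$ and $W=\mathbb F_p[\Gamma]\rtimes\Gamma$. Suppose there is a homomorphism $G\to W$ sending the $x_s$ to lifts of the standard generators of $\Gamma$, and $z$ to $1\in\mathbb F_p[\Gamma]$.

Let $I\subset\mathbb F_p[\Gamma]$ be the augmentation ideal. The group $W$ acts on $M=\mathbb F_p\oplus\mathbb F_p[\Gamma]/I^m$ by
$$(u,\gamma)(c,v)=(c,\,cu+\gamma v).$$
This module is $m$-filtered by $M^i=I^{i-1}/I^m$ for $i\ge1$. We have
$$\sigma_m(w)(1,0)=\prod_s(a_s-1)\in I^{m-1}/I^m.$$
This is a product of $m-1<q$ nonzero linear forms in $\mathbb F_p[T_1,T_2,T_3]/(T_1^q,T_2^q,T_3^q)$, so it is nonzero. Hence $w\notin G_{(n)}$.

For $G=\mathbb Z_p^3*\mathbb Z_p$, the homomorphism exists by the universal property.

For $F=k_0(t_1,t_2,t_3)$, let $E=k_0(s_1,s_2,s_3)$ with $s_i^q=t_i$, so that $\operatorname{Gal}(E/F)=\Gamma$. The conjugates of $1+s_1+s_2+s_3$ are pairwise non-associate irreducible polynomials. Adjoining their $p$-th roots gives a Galois extension of $F$ whose group is an extension of $\Gamma$ by $\mathbb F_p[\Gamma]$. This group is $W$, because $H^2(\Gamma,\mathbb F_p[\Gamma])=0$. Commuting lifts $x_s$ are supplied by the map $\mathbb Z_p^3\cong G_{F'}(p)\to G_F(p)$, where $F'=k_0((t_1))((t_2))((t_3))$. ∎

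## 4. Proof of Theorem A

Put $m=n-1\ge4$. Steps 1–3 treat case (1).

### Step 1. Two logarithmic derivatives

Extend the $p$-adic valuation from $\mathbb Q$ to $k_0$. Take its Gauss extension with respect to a transcendence basis of $F/k_0$, and extend that to $F$. Let $\mathcal O$ be the valuation ring and $k$ the residue field.

The field $k$ is finitely generated of transcendence degree at least 2 over an algebraically closed field of characteristic $p$. Choose $x,y\in\mathcal O$ whose residues $\bar x,\bar y$ are two members of a separating transcendence basis. Let $\partial_x,\partial_y$ be the corresponding derivations of $k$. If $F=k_0(x,y)$, we use the given $x,y$.

For $a\in\mathcal O^\times$, put
$$\omega(a)=\big(X(a),Y(a)\big)=\big(\partial_x\bar a/\bar a,\ \partial_y\bar a/\bar a\big)\in k^2.$$
Since $\mathcal O^\times/\mathcal O^{\times p}$ embeds in $V$, we can extend $\omega=(X,Y)$ to an additive map $V\to k^2$.

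For every $a\ne0,1$ we have $\det(\omega(a),\omega(1-a))=0$. There are three cases.

* If $a$ and $1-a$ are units, then $\omega(1-a)=-\frac{\bar a}{1-\bar a}\,\omega(a)$.
* If one lies in the maximal ideal, the other has residue 1 and is killed by $\omega$.
* If $a\notin\mathcal O$, then $(1-a)/a$ has residue $-1$, so $\omega(1-a)=\omega(a)$.

The Merkurjev–Suslin theorem now gives
$$\chi\cup\chi'=0\ \Longrightarrow\ \omega(\chi)\text{ and }\omega(\chi')\text{ are linearly dependent over }k. \tag{4.1}$$

Put $u=1/(\bar x-\bar y)$. The values of $\omega$ on $x,\ x-1,\ x-y,\ y,\ y-1$ are
$$\big(\tfrac1{\bar x},0\big),\quad\big(\tfrac1{\bar x-1},0\big),\quad(u,-u),\quad\big(0,\tfrac1{\bar y}\big),\quad\big(0,\tfrac1{\bar y-1}\big).$$
They are linearly independent over $\mathbb F_p$. So there are additive maps $Z,Z':V\to\mathbb F_p$ that factor through $\omega$ and take the values $(1,0,0,0,0)$ and $(0,1,0,0,0)$ on these five elements.

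Choose an additive $\varepsilon:k\to\mathbb F_p$ with $\varepsilon(u/(\bar y-1))\neq0$. Let $g\in G_{(m)}$ be the element given by Lemma 2.1 for
$$L=\operatorname{ad}(Z)^{m-4}\Big(\big[[X,Z],[Y,Z']\big]-\big[[Y,Z],[X,Z']\big]\Big).$$

### Step 2. The element $g$ lies in $N_n(G)$

Let $\rho:G\to U_n$ have superdiagonal $\chi_1,\dots,\chi_m$.

Suppose first that $\omega(\chi_i)=0$ for some $i$. Then the superdiagonal matrices $\mathbf X,\mathbf Y,\mathbf Z,\mathbf Z'$ all have entry 0 at $(i,i+1)$. Every product of $m$ of them vanishes.

Otherwise, (4.1) shows that all the $\omega(\chi_i)$ lie on one line in $k^2$. Then $\mathbf X$ and $\mathbf Y$ are linearly dependent over $k$. Since $L$ is bilinear and alternating in $X,Y$, it again vanishes.

In both cases $\rho(g)=1$.

### Step 3. The element $g$ does not lie in $G_{(n)}$

Let $\mathcal U\subset\mathbb A^2$ be the complement of the five lines
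$$x=0,\quad x=1,\quad x=y,\quad y=0,\quad y=1,$$
and let $\Pi=\pi_1(\mathcal U(\mathbb C))$. The five meridians form a basis of $H_1(\Pi)$. Projection to $y$ is a fibre bundle over $\mathbb C\setminus\{0,1\}$, with fibre $\mathbb C\setminus\{0,1,y\}$. Hence $\Pi=\mathsf F_3\rtimes\mathsf F_2$, where both factors are free and $\mathsf F_2$ acts trivially on $H_1(\mathsf F_3)$.

Let $M=\mathbb F_p[\mathsf F_3]/I^{m+1}$, filtered by the powers of the augmentation ideal $I$. Let $\mathsf F_3$ act by left multiplication and $\mathsf F_2$ by automorphisms. Then $\Pi$ acts trivially on $\operatorname{gr}M$. Denote the values of $\sigma_1$ on the five meridians by $A,B,C,A',B'$, in the above order. By the Magnus expansion, $\operatorname{gr}M$ is the free associative algebra on three letters, truncated above degree $m$. The operators $A,B,C$ are left multiplication by these letters.

At an intersection point of the lines, the product of the local meridians is central in the local fundamental group. So the sum of the corresponding operators commutes with each of them. The points $(0,1),(1,0),(0,0),(1,1)$ give
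$$[B',A]=[A',B]=0,\qquad[A',A]=[A,C],\qquad[B',B]=[B,C]. \tag{4.2}$$

We have $\pi_1^{\text{ét}}(\mathcal U_{k_0})\cong\widehat\Pi$. For a suitable choice of $p$-th root of unity, the Kummer classes of the five linear equations are dual to the meridians. The point $(x,y)\in\mathcal U(F)$ gives a homomorphism $G_F\to\widehat\Pi$. It makes $M$ an $m$-filtered $G$-module with
$$\sigma_1=[x]A+[x-1]B+[x-y]C+[y]A'+[y-1]B'.$$
Thus $\mathbf Z=A$, $\mathbf Z'=B$, and
$$\mathbf X=\frac A{\bar x}+\frac B{\bar x-1}+uC,\qquad \mathbf Y=\frac{A'}{\bar y}+\frac{B'}{\bar y-1}-uC.$$
By (4.2),
$$\begin{aligned}
[\mathbf X,A]&=-\tfrac1{\bar x-1}[A,B]-u[A,C],&\qquad [\mathbf Y,B]&=\big(\tfrac1{\bar y-1}+u\big)[B,C],\\
[\mathbf Y,A]&=\big(\tfrac1{\bar y}+u\big)[A,C],& [\mathbf X,B]&=\tfrac1{\bar x}[A,B]-u[B,C].
\end{aligned}$$

In $L(\mathbf X,\mathbf Y,\mathbf Z,\mathbf Z')$, the word $A^{m-3}B^2C$ occurs only in the term $\operatorname{ad}(A)^{m-4}[[A,B],[B,C]]$. Its coefficient is
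$$-\frac1{\bar x-1}\Big(\frac1{\bar y-1}+u\Big)=-\frac u{\bar y-1}.$$
By the choice of $\varepsilon$, we get $\sigma_m(g)\ne0$. Hence $g\notin G_{(n)}$, which proves case (1).

### Step 4. Case (2)

Let $g$ be the element constructed above for $\bar k_0(x,y)$, and let $g_0$ be its image in $G=G_F(p)$. By functoriality of $N_n$, we have $g_0\in N_n(G)$.

A rational point of $\mathcal U$ gives a splitting $\pi_1^{\text{ét}}(\mathcal U_{k_0})=\widehat\Pi\rtimes G_{k_0}$. This group acts on $M'=\mathbb F_p[[\widehat\Pi]]/J^n$, where $J$ is the augmentation ideal, by left multiplication and automorphisms. The group $G_{k_0}$ acts trivially on $J/J^2$, because the five Kummer classes and $\mu_p$ are defined over $k_0$. So $M'$ is an $m$-filtered $G$-module.

The element $g_0$ acts on $M'$ as left multiplication by the image of $g$ in the ring $M'$. This image is not 1, since $M$ is an $M'$-module on which $g$ acts nontrivially. Hence $g_0\notin G_{(n)}$. ∎

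## 5. Reduction of Theorem B

From now on $p$ is odd, so $[-1]=0$. If $F$ is finite, then $G=\mathbb Z_p$ is free and Theorem B is known. We therefore assume that $F$ is infinite.

Put $\lambda(x)=[x]\wedge[1-x]$ for $x\ne0,1$, and let $R\subseteq\Lambda^2V$ be the span of these elements. By Merkurjev–Suslin, $R$ is the kernel of the cup product.

**Proposition 5.1.** *Let $\phi:\Lambda^2V\times V\to\mathbb F_p$ be bilinear, with $\phi(\lambda(x),[x])=0$ for all $x\ne0,1$. Then there is a linear form $\eta$ on $\Lambda^3V$ such that $\phi(r,v)=\eta(r\wedge v)$ for all $r\in R$ and $v\in V$.*

We prove this in §§6–8.

*Proof of Theorem B, assuming Proposition 5.1.* Let $g\in N_4(G)$. By the known case $n=3$, we have $g\in G_{(3)}=\gamma_3(G)G^p$. The $p$-th power map is a homomorphism modulo $\gamma_3(G)G_{(4)}$. So, with $\ell=[[X_1,X_2],X_3]$, there are $\Phi$ and $s\in G$ such that
$$g\equiv\ell_G(\Phi)\,s^p\pmod{G_{(4)}}.$$
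For $p\ge5$ we take $s=1$.

Put $\phi(a\wedge b,c)=\Phi(a,b,c)-\Phi(b,a,c)$. Suppose that $\chi_1\cup\chi_2=\chi_2\cup\chi_3=0$. By the vanishing of triple Massey products [Ma, EMa, MT3] and Dwyer's theorem [D], some $\rho:G\to U_4$ has superdiagonal $\chi_1,\chi_2,\chi_3$. Since $\rho(g)=1$, formula (2.2) gives
$$\phi(\chi_1\wedge\chi_2,\chi_3)-\phi(\chi_2\wedge\chi_3,\chi_1)+\chi_1(s)\chi_2(s)\chi_3(s)=0.$$
The triples $(\chi,\chi,\chi)$ show that $s\in G_{(2)}$, so $s^p\in G_{(4)}$. The triples $([x],[x],[1-x])$ then show that $\phi(\lambda(x),[x])=0$. Thus Proposition 5.1 applies to $\phi$.

Let $\theta$ be a character of $G_{(3)}/G_{(4)}$. Identify $a\wedge b$ with $a\otimes b-b\otimes a$, so that $t_\theta\in\Lambda^2V\otimes V$. By the Jacobi identity, the cyclic sum of $t_\theta$ is zero. The cyclic sum of $(a\wedge b)\otimes c$ is the full antisymmetrization of $a\otimes b\otimes c$, and antisymmetrization embeds $\Lambda^3V$ in $V^{\otimes3}$. Hence $t_\theta$ maps to 0 in $\Lambda^3V$.

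Next fix $g_3\in G$ and put $\theta'=\theta([\,\cdot\,,g_3])$, a character of $G_{(2)}/G_{(3)}$. The group $G/G_{(3)}$ has class at most 2 and exponent dividing $p$. It therefore becomes elementary abelian under the law $g_1+g_2=g_1g_2[g_1,g_2]^{-1/2}$. Extend $\theta'$ to a continuous character $\tilde\theta$ for this law. Then
$$\tilde\theta(g_1g_2)-\tilde\theta(g_1)-\tilde\theta(g_2)=\tfrac12\,t_\theta(g_1,g_2,g_3).$$
So $t_\theta(\cdot,\cdot,g_3)$ is a coboundary and lies in $R$. As $g_3$ was arbitrary, $t_\theta\in R\otimes V$.

Proposition 5.1 now gives $\theta(g)=\Phi(t_\theta)=\phi(t_\theta)=0$. This holds for all $\theta$, so $g\in G_{(4)}$. ∎

## 6. A cocycle

Fix $\phi$ as in Proposition 5.1. Call a tuple of vectors in a $d$-dimensional space *generic* if every subtuple of length at most $d$ is linearly independent. We write $\delta$ for the usual alternating coboundary of functions on generic tuples.

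Let $u_1,\dots,u_4$ be generic in a plane with area form $\langle\,,\rangle$. Put $d_{ij}=[\langle u_i,u_j\rangle]=d_{ji}$, and define
$$P=d_{12}+d_{34},\qquad Q=d_{13}+d_{24},\qquad S=d_{14}+d_{23},$$
$$\beta(u_1,\dots,u_4)=P\wedge Q+Q\wedge S+S\wedge P=(P-S)\wedge(Q-S).$$
By the Plücker relation, $P-S=[r]$ and $Q-S=[1-r]$ for a cross-ratio $r$ of the four lines. So $\beta=\lambda(r)$ depends only on those lines. The hypothesis on $\phi$, applied to $r$ and $1-r$, allows us to define
$$\tau(u_1,\dots,u_4)=\phi(\beta,P)=\phi(\beta,Q)=\phi(\beta,S).$$
A transposition of the $u_i$ induces a transposition of $P,Q,S$. Hence $\beta$ and $\tau$ are alternating. Expanding $\beta$ gives
$$\beta=\tfrac12\sum_{\pi\in S_4}\operatorname{sgn}(\pi)\,d_{\pi(1)\pi(2)}\wedge d_{\pi(1)\pi(3)}. \tag{6.1}$$

For vectors in $F^3$, put $\Delta(u,v,w)=[\det(u,v,w)]$. The symbols $\beta(l\mid\dots)$ and $\tau(l\mid\dots)$ refer to the plane $F^3/Fl$ with area form $\det(l,\cdot,\cdot)$. For five generic vectors $u_i\in F^2$, or $l_i\in F^3$, we have
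$$\sum_i(-1)^i\beta(u_1,..,\hat u_i,..,u_5)=0,\qquad\sum_i(-1)^i\beta(l_i\mid l_1,..,\hat l_i,..,l_5)=0. \tag{6.2}$$
Indeed, by (6.1) these sums are multiples of the $S_5$-alternations of $d_{12}\wedge d_{13}$ and of $\Delta(l_1,l_2,l_3)\wedge\Delta(l_1,l_2,l_4)$. Each of these two expressions is fixed by a transposition.

Define an alternating function on generic 5-tuples in $F^3$ by
$$f(l_1,\dots,l_5)=\sum_{i=1}^5(-1)^{i-1}\tau(l_i\mid l_1,..,\hat l_i,..,l_5).$$
By (6.2), rescaling the determinant does not change $f$. So $f$ is $GL_3(F)$-invariant and is defined on any three-dimensional space.

Multiplying $l_1$ by $a$ adds $2[a]$ to $P$ in the first summand, and $[a]$ in the others. By (6.2) again,
$$f(al_1,l_2,\dots,l_5)-f(l_1,\dots,l_5)=\phi\big(\beta(l_1\mid l_2,\dots,l_5),[a]\big). \tag{6.3}$$

For six generic vectors in $F^4$, with the bar again denoting projection,
$$\sum_i(-1)^if(w_i\mid w_0,..,\hat w_i,..,w_5)=0. \tag{6.4}$$
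This holds because each term $\tau(w_i,w_j\mid\dots)$ occurs twice, with opposite signs.

**Lemma 6.1.** $\delta f=0$.

*Proof.* Let $\Theta$ be the value of $\delta f$ on a generic tuple $(a_0,a_1,b_0,b_1,c_0,c_1)$. We may assume that the projective lines $a_0a_1$, $b_0b_1$, $c_0c_1$ are not concurrent. Indeed, prepending a general seventh vector and using $\delta\delta f=0$ expresses $\Theta$ through values on tuples of this kind.

For distinct members $u,v$ of the tuple, let $w_1,\dots,w_4$ be the other four, in any order. Put
$$\beta_{u,v}=\operatorname{sgn}(v,u,w_1,\dots,w_4)\,\beta(u\mid w_1,\dots,w_4),\qquad P_{u,v}=\Delta(u,w_1,w_2)+\Delta(u,w_3,w_4).$$
Whatever orders are chosen,
$$\Theta=\sum_{u\ne v}\phi(\beta_{u,v},P_{u,v}).$$
By (6.2), all row and column sums of the array $(\beta_{u,v})$ vanish. Multiplying one vector $l$ by $t$ adds $(1+\mathbf 1_{u=l}-\mathbf 1_{v=l})[t]$ to $P_{u,v}$. It therefore leaves $\Theta$ unchanged.

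After changing coordinates and rescaling, we may assume
$$a_i=(0,1,-x_i),\qquad b_j=(-y_j,0,1),\qquad c_k=(1,-z_k,0).$$
Put $\xi_a=[x_0-x_1]$, $\xi_b=[y_0-y_1]$ and $\xi_c=[z_0-z_1]$. Then
$$\Delta(a_i,b_j,c_k)=[1-x_iy_jz_k],\quad\Delta(a_0,a_1,b_j)=\xi_a+[y_j],\quad\Delta(a_0,a_1,c_k)=\xi_a.$$
These formulas, and those below, remain valid under the cyclic substitution $a\to b\to c\to a$, $x\to y\to z\to x$. This substitution is an even permutation of the six vectors.

Write $i'=1-i$. We choose the orders so that
$$\begin{aligned}
P_{a_i,a_{i'}}&=\Delta(a_i,b_0,b_1)+\Delta(a_i,c_0,c_1)=\xi_b+\xi_c+[x_i],\\
P_{a_i,b_{j'}}&=\Delta(a_0,a_1,b_j)+\Delta(a_i,c_0,c_1)=\xi_a+\xi_c+[x_i]+[y_j],\\
P_{a_i,c_{k'}}&=\Delta(a_0,a_1,c_k)+\Delta(a_i,b_0,b_1)=\xi_a+\xi_b,
\end{aligned}$$
and cyclically. The $\xi$-part of $P_{u,v}$ depends only on $v$, so it contributes nothing to $\Theta$. Using the vanishing of a row sum, we find that the element paired with $[x_i]$ is
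$$\Omega_i=\beta_{a_i,a_{i'}}+\sum_j\beta_{a_i,b_j}+\sum_k\beta_{c_k,a_{i'}}=\sum_k\big(\beta_{c_k,a_{i'}}-\beta_{a_i,c_{k'}}\big).$$
Inserting the signs gives
$$\Omega_i=\sum_k(-1)^{i+k}\big(\beta(a_i\mid a_{i'},c_k,b_0,b_1)-\beta(c_k\mid c_{k'},a_i,b_0,b_1)\big).$$

Fix $i,k$ and put $D_j=[1-x_iy_jz_k]$. Adding a common element to $P,Q,S$ does not change $\beta$. Up to such a shift, the triples $(P,Q,S)$ of the two terms are
$$(\xi_b,\ [y_0]+D_1,\ [y_1]+D_0)\qquad\text{and}\qquad(\xi_b+[x_iz_k],\ D_1,\ D_0).$$
The difference of the two terms is therefore
$$\lambda(x_iy_0z_k)-\lambda(x_iy_1z_k)+\xi_b\wedge[y_0/y_1]+[y_0]\wedge[y_1].$$
The last two summands do not depend on $k$ and cancel in $\Omega_i$. Thus
$$\Omega_i=\sum_{j,k}(-1)^{i+j+k}\lambda(x_iy_jz_k).$$
Adding the cyclic analogues for $[y_j]$ and $[z_k]$, we obtain
$$\Theta=\sum_{i,j,k}(-1)^{i+j+k}\phi\big(\lambda(x_iy_jz_k),[x_iy_jz_k]\big)=0.\qquad∎$$

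## 7. The cocycle is a coboundary

Write $GL_r=GL_r(F)$, and let $T_r$ be its diagonal subgroup. Homology and cohomology have coefficients in $\mathbb F_p$ unless stated otherwise. We use three known results.

**(F1)** (Suslin [S], Nesterenko–Suslin [NS].) The map $H_4(GL_4)\to H_4(GL_\infty)$ is an isomorphism. Moreover $H_r(GL_r,GL_{r-1})\cong K_r^M(F)/p$. Under this isomorphism, the product of classes $[a_1],\dots,[a_r]\in H_1(GL_1)$ corresponds to $\pm\{a_1,\dots,a_r\}$.

**(F2)** ([GKR, Theorem G] with $n=3$; see also [Mi].) For odd $p$, the map $H_3(GL_2)\to H_3(GL_3)$ is injective.

**(F3)** The groups $K_*(F;\mathbb Z/p)$ are spanned by the products $\mathsf b^i\{a_1,\dots,a_j\}$, where the Bott element $\mathsf b$ comes from $\pi_2(BF^\times;\mathbb Z/p)$.

Statement (F3) is a standard consequence of the norm residue theorem [V] and the multiplicative motivic spectral sequence [FS], [W, VI.4]. The $E_2$-page is a polynomial algebra over $K^M_*(F)/p$ on the class detecting $\mathsf b$, so it is generated by permanent cycles.

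**Lemma 7.1.** *The groups $H_4(T_3)$ and $H_4(GL_3)$ have the same image in $H_4(GL_4)$.*

*Proof.* Let $\mathcal B=BGL_\infty^+$, and let $\mathcal D\subseteq H_*(\mathcal B)$ be the subalgebra generated by $H_*(GL_1)$. We first show that $\mathcal D$ contains $H_4(\mathcal B)$.

Since $\mathcal D$ is a Hopf subalgebra, any map to $\mathcal B$ given by an integral combination of one-dimensional representations has homology image in $\mathcal D$. Consider the product map $(BF^\times)^{\wedge r}\to\mathcal B$. Its pullback to $(BF^\times)^r$ is such a combination, namely $\prod_s(L_s-1)$, where the $L_s$ are the coordinate characters. The map from the product to the smash product is onto in homology. Hence the product map also has homology image in $\mathcal D$. Every product in (F3) factors through one of these maps. So the mod $p$ Hurewicz image lies in $\mathcal D$.

We have $\mathcal B\simeq BF^\times\times\widetilde{\mathcal B}$ via the H-space product, where $\widetilde{\mathcal B}$ is the universal cover. Whitehead's exact sequence [Wh] for $\widetilde{\mathcal B}$, localized at $p$, is
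$$\pi_4\to H_4(\widetilde{\mathcal B};\mathbb Z_{(p)})\to\Gamma(\pi_2)\to\pi_3\to H_3(\widetilde{\mathcal B};\mathbb Z_{(p)})\to0.$$
As $p$ is odd, $\Gamma(\pi_2)$ is generated by the cross terms $\gamma(x+y)-\gamma(x)-\gamma(y)$. By naturality applied to $S^2\times S^2\to\widetilde{\mathcal B}$, these are the images of the Pontryagin products $xy$. Thus $\pi_3$ maps isomorphically to $H_3$, and $H_4$ is generated by Hurewicz classes and these products.

The universal coefficient sequences now show that, in degrees at most 4, the algebra $H_*(\widetilde{\mathcal B})$ is generated by mod $p$ Hurewicz classes. Hence $H_4(\mathcal B)\subseteq\mathcal D$. By (F1), the map $H_4(T_4)\to H_4(GL_4)$ is onto.

By the Künneth formula and conjugation, every $z\in H_4(GL_4)$ is therefore a class from $T_3$ plus the image of some $t\in V^{\otimes4}$. Suppose $z$ comes from $GL_3$. By (F1), $t$ vanishes in $K_4^M(F)/p$. So $t$ is a sum of tensors having two adjacent factors $[a],[1-a]$. By (F1) for $r=2$, the product of these two factors in $H_2(GL_2)$ comes from $H_2(GL_1)$. Hence the image of $t$ also comes from $T_3$. ∎

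We use the following standard principle. If a group acts on a resolution $C_\bullet\to\mathbb F_p$, then invariant cocycles on $C_\bullet$ define group cohomology classes. This is compatible with restriction and with equivariant maps of resolutions.

All complexes of generic tuples below are resolutions. Indeed, $F$ is infinite, so any cycle can be coned off with a general new vertex. In particular, $f$ defines a class $[f]\in H^4(GL_3)$.

**Lemma 7.2.** $[f]=0$.

*Proof.* By Lemma 7.1, it suffices to show that $[f]$ extends to $GL_4$ and vanishes on $T_3$.

*Extension to $GL_4$.* Use tuples of pairs $(u_i,v_i)$ of vectors in $F^4$ that are jointly generic. Let $\mathbf u=(u_0,u_1,\dots)$, and let $\mathbf u^i$ be $\mathbf u$ with $u_i$ replaced by $v_i$. Let $\partial_i$ omit the entry with index $i$. Define the invariant cochain
$$c=\sum_{i=0}^4f(u_i\mid\mathbf u^i).$$
By Lemma 6.1 and (6.4),
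$$\delta c=-\sum_{i=0}^5(-1)^if(u_i\mid\partial_i\mathbf u)=0.$$

Now restrict to $GL_3$, and to tuples that remain generic after adding $e_4$. The cochain $c'=\sum_{i=0}^3f(u_i\mid e_4,\mathbf u^i)$ is $GL_3$-invariant. The same two identities give
$$\delta c'=c-\sum_{i=0}^4(-1)^if(u_i\mid e_4,\partial_i\mathbf u)=c-f(e_4\mid\mathbf u).$$
So $[c]$ restricts to $[f]$.

*Vanishing on $T_3$.* Use tuples in $F^3$ that remain generic after adding $e_1,e_2,e_3$. Let $t(l)$ be the first coordinate of $l$. The two cochains
$$\begin{aligned}
\kappa(l_0,\dots,l_3)&=f\big(t(l_0)e_1,l_0,\dots,l_3\big),\\
\kappa'(l_0,\dots,l_3)&=\phi\big(\beta(e_1\mid e_2,l_1,l_2,l_3),\,[t(l_1)/t(l_0)]\big)
\end{aligned}$$
are $T_3$-invariant. Put
$$\nu(l_0,\dots,l_4)=\phi\big(\beta(e_1\mid l_1,\dots,l_4),\,[t(l_1)/t(l_0)]\big).$$
By (6.3), Lemma 6.1 and (6.2), we have $\delta\kappa=f+\nu$.

The cochain $\kappa'$ is the cup product of the 1-cocycle $[t(l_1)/t(l_0)]$ with the 2-cochain $\beta(e_1\mid e_2,\cdot,\cdot,\cdot)$. By (6.2), the latter has coboundary $\beta(e_1\mid\cdot,\cdot,\cdot,\cdot)$. Hence $\delta\kappa'=-\nu$, and $f=\delta(\kappa+\kappa')$. ∎

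**Lemma 7.3.** *There is an alternating $GL_3$-invariant function $h$ on generic 4-tuples in $F^3$ such that $f=\delta h$.*

*Proof.* Let $C_\bullet$ be the oriented chain complex of the simplicial complex of generic finite subsets of $F^3$. Consider the spectral sequence
$$E^1_{i,j}=H_j(GL_3;C_i)\Rightarrow H_{i+j}(GL_3).$$
We show that all differentials leaving $E^2_{4,0}$ vanish. The additive group of $F$ has trivial reduced mod $p$ homology, since $\operatorname{char}F\ne p$.

*Target $(0,3)$.* The stabilizer of a vertex is $F^2\rtimes GL_2$, so $E^1_{0,3}=H_3(GL_2)$. By (F2), this group injects into the abutment. No nonzero differential can reach it.

*Target $(1,2)$.* The stabilizer of an edge is $F^2\rtimes(S_2\times F^\times)$, and $S_2$ reverses the orientation. As $p$ is odd, $E^1_{1,2}=0$.

*Target $(2,1)$.* We have $E^1_{2,1}=H_1(S_3;\operatorname{sgn})$, which vanishes for $p\ge5$. For $p=3$ it is generated by the image of $H_1(A_3)$. Put $v=e_1+e_2+e_3$. The chain $(v,e_1,e_2,e_3)$ is $A_3$-invariant. Its boundary is $(e_1,e_2,e_3)$ minus the $A_3$-norm of $(v,e_1,e_2)$. The norm term induces zero on $H_1(A_3;-)$, because it factors through a free module. So $d^1:E^1_{3,1}\to E^1_{2,1}$ is onto, and $E^2_{2,1}=0$.

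Thus $H_4(GL_3)\to H_4\big((C_\bullet)_{GL_3}\big)$ is onto. Dually, the degree-four cohomology of alternating invariant cochains injects into $H^4(GL_3)$. Now apply Lemma 7.2. ∎

## 8. Proof of Proposition 5.1

A generic 4-tuple in $F^3$ is determined up to $GL_3$ by its linear relation $\sum x_il_i=0$. We can therefore regard $h$ as an alternating function $h(x_1,\dots,x_4)$ on $(F^\times)^4$ that is invariant under simultaneous scaling.

Let $u_1,\dots,u_5\in F^2$ be generic. Let $l_1,\dots,l_5$ be the images of the standard basis in
$$F^5\big/\big\{(\langle u,u_j\rangle)_j: u\in F^2\big\}.$$
These vectors are generic, and the relation omitting $l_i$ has coefficients $\mathbf x_i=(\langle u_i,u_j\rangle)_{j\ne i}$. Hence
$$f(l_1,\dots,l_5)=\sum_{i=1}^5(-1)^{i-1}h(\mathbf x_i).$$
Complementary minors of the two configurations agree up to signs and a common factor. So $\beta(l_1\mid l_2,\dots,l_5)=\beta(u_2,\dots,u_5)$.

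For a function $H$ on $(F^\times)^4$, put $D_i^aH(x)=H(\dots,ax_i,\dots)-H(x)$. Define
$$h_a=D_1^ah,\qquad h_{a,b}=D_2^bh_a,\qquad h_{a,b,c}=D_3^ch_{a,b}.$$
Scaling $u_i$ does not change $\mathbf x_i$ up to a common factor. Multiplying $u_1$ by $a$ amounts to dividing $l_1$ by $a$. Therefore (6.3) gives
$$\phi\big(\beta(u_2,\dots,u_5),[a]\big)=\sum_{i=2}^5(-1)^ih_a(\mathbf x_i). \tag{8.1}$$

Take differences in (8.1), first for scaling $u_2$ by $b$ and then for scaling $u_3$ by $c$. The left side and the terms $i=2,3$ disappear. This leaves
$$h_{a,b,c}(\mathbf x_4)=h_{a,b,c}(\mathbf x_5).$$
Choose $\langle u_4,u_5\rangle=1$ and $u_j=y_ju_4+x_ju_5$ for $j\le3$. We obtain
$$h_{a,b,c}(x_1,x_2,x_3,1)=h_{a,b,c}(y_1,y_2,y_3,1)$$
whenever the three ratios $x_j/y_j$ are distinct. Since $F$ is infinite, any two triples can be compared with a common third one. So $h_{a,b,c}$ is a constant, which we call $\eta(a,b,c)$.

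The identity
$$h_{aa',b,c}(x)=h_{a,b,c}(a'x_1,x_2,x_3,x_4)+h_{a',b,c}(x)$$
shows that $\eta$ is a homomorphism in $a$. It is alternating because $h$ is. Hence $\eta$ is a linear form on $\Lambda^3V$.

A function that is independent of one variable, and antisymmetric in that variable and another, is zero. We apply this twice. Applied to $h_{a,b}(x)-\eta(a,b,x_3/x_4)$ and the variables $x_3,x_4$, it gives
$$h_{a,b}(x)=\eta(a,b,x_3/x_4).$$
Applied to $h_a(x)-\eta(a,x_2/x_4,x_3/x_4)$ and the variables $x_2,x_3$, it then gives
$$h_a(x)=\eta\Big([a]\wedge\big([x_2]\wedge[x_3]+[x_3]\wedge[x_4]+[x_4]\wedge[x_2]\big)\Big).$$

Substituting this in (8.1) and using (6.1), we find
$$\phi\big(\beta(u_2,\dots,u_5),[a]\big)=\eta\big(\beta(u_2,\dots,u_5)\wedge[a]\big).$$
Every $\lambda(r)$ has the form $\beta(u_2,\dots,u_5)$, and these elements span $R$. This proves Proposition 5.1 and completes the proof of Theorem B. ∎
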